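\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Littlewood's problem on the zeros of cosine polynomials]{New lower and upper bounds for Littlewood's problem on the zeros of cosine polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Littlewood asked for the least number $Z(N)$ of zeros in a period of a sum $\sum_{n\in A}\cos nt$ over $N$ distinct non-negative integers. We prove that
$$\frac{\log N}{\log\log N}\ll Z(N)\le \exp\Big(O\big(\sqrt{\log N\log\log N}\big)\Big).$$
The lower bound is exponentially larger than Bedert's bound $(\log\log N)^{1-o(1)}$. The upper bound replaces $O((N\log N)^{2/3})$ and shows that $Z(N)$ grows more slowly than every power of $N$.
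\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For a finite set $A$ of non-negative integers put $f_A(t)=\sum_{n\in A}\cos nt$. Write $Z(g)$ for the number of zeros of a function $g$ in $[0,2\pi]$. Problem 22 of Littlewood's collection \cite{littlewood} is the following.
\begin{prob}
Estimate $Z(N)=\min_{|A|=N}Z(f_A)$.
\end{prob}
Littlewood suggested that the answer might be close to $N$. Borwein, Erd\'elyi, Ferguson and Lockhart \cite{befl} refuted this by showing that $Z(N)\ll N^{5/6}\log N$. Ju\v skevi\v cius and Sahasrabudhe \cite{js} and Konyagin \cite{konzeros} sharpened their bound to $Z(N)\ll (N\log N)^{2/3}$. In the other direction, Erd\'elyi \cite{erd1} and Sahasrabudhe \cite{saha} proved that $Z(N)\to\infty$, and the bounds in \cite{saha,erd2} are powers of $\log\log\log N$. The strongest lower bound that we know of is due to Bedert. Like its predecessors, it applies to all cosine polynomials
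\begin{equation}\label{eq:g}
g(t)=\sum_{n=0}^N a_n\cos nt,\qquad a_n\in S,
\end{equation}
where $S\subset\mathbf Z$ is finite. We put $M(S)=\max_{s\in S}|s|$.
\begin{theorem}[\cite{bedert}]\label{thm:old}
If $g$ is as in \eqref{eq:g} and $|g(0)|$ is large, then
$$Z(g)+1\gg\frac{1}{1+\log M(S)}\cdot\frac{\log\log|g(0)|}{\log\log\log|g(0)|}.$$
\end{theorem}
Our first result removes a logarithm from this bound.
\begin{theorem}\label{thm:lower}
Let $g$ be as in \eqref{eq:g} with $|g(0)|\ge3$, and let $g$ change sign $d-1$ times in a period. Then
\begin{equation}\label{eq:main}
\log|g(0)|\ll M(S)^2\,d\log(2M(S)d).
\end{equation}
Consequently
$$Z(g)+1\gg\frac1{M(S)^2}\cdot\frac{\log|g(0)|}{\log\log|g(0)|},$$
and in particular $Z(N)\gg\log N/\log\log N$.
\end{theorem}
Inequality \eqref{eq:main} implies Theorem \ref{thm:old} for every value of $M(S)$. Some power of $M(S)$ is needed in it, because Belov and Konyagin \cite{bk} constructed non-negative cosine polynomials whose integer coefficients are bounded by a power of $\log g(0)$.

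In view of Littlewood's suggestion and of the known constructions, one would next hope to prove $Z(N)\gg N^c$ for some $c>0$. Our second result shows that this is false.
\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that for every $N\ge3$ some set $A\subset[0,2N]$ of $N$ integers satisfies
$$Z(f_A)\le\exp\big(C\sqrt{\log N\log\log N}\big).$$
\end{theorem}
We do not determine the order of $Z(N)$. In particular, we leave open whether it is bounded by a power of $\log N$.

\section{Notation, prerequisites and organisation of the paper}
We write $e(t)=e^{2\pi it}$ and $\mathbf T=\mathbf R/\mathbf Z$. Norms of $1$-periodic functions are taken on $\mathbf T$. The constants implied by $O$ and $\ll$ are absolute. We fix a smooth even function $\varphi$ on $\mathbf R$ which equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$ and is non-increasing on $[0,\infty)$.

\bigskip

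As in \cite{erd1,erd2,saha,bedert}, the proof of the lower bound starts by showing that a polynomial with few zeros has piecewise periodic coefficients. Section \ref{sec:3} does this with a singly exponential number of pieces. Section \ref{sec:4} shows that the breaks between the pieces can be seen at only $O(M(S)^2d)$ scales. Section \ref{sec:5} uses the remaining scales to prove Theorem \ref{thm:lower}. Sections \ref{sec:6} and \ref{sec:7} prove Theorem \ref{thm:upper} and can be read independently.

\bigskip

We need the solution of Littlewood's $L^1$ conjecture \cite{konl1,mps} in the following form.
\begin{theorem}[McGehee, Pigno and Smith \cite{mps}]\label{thm:mps}
For integers $n_1<\dots<n_k$ and complex numbers $c_j$ we have $\|\sum_jc_je(n_jt)\|_1\gg\sum_j|c_j|/j$.
\end{theorem}
We also need a variant of Paley's inequality. Such variants, and their proof by a recursion of Rudin--Shapiro type, go back to Fournier \cite{fournier}.
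\begin{lemma}\label{lem:paley}
Let $0<n_1<\dots<n_r$ be integers, and suppose that $\hat f$ vanishes on $[n_j-n_{j-1},n_j)$ for $2\le j\le r$. Then $\sum_j|\hat f(n_j)|\le\sqrt{er}\,\|f\|_1$.
\end{lemma}
\begin{proof}
Choose $c_j$ with $|c_j|=r^{-1/2}$ and $\bar c_j\hat f(n_j)\ge0$. Put $P_0=0$, $Q_0=1$ and
$$P_j=P_{j-1}+c_je(n_jt)\overline{Q_{j-1}},\qquad Q_j=Q_{j-1}-c_je(n_jt)\overline{P_{j-1}}.$$
Then $|P_r|^2+|Q_r|^2=(1+1/r)^r\le e$. By induction, the frequencies of $P_j$ and of $Q_j-1$ lie in $[1,n_j]$. Hence $\int f\overline{P_r}=\sum_j\bar c_j\hat f(n_j)$.
\end{proof}
The construction uses two standard probabilistic facts.
\begin{itemize}
\item \emph{Concentration} (Bernstein). A sum of independent mean-zero variables, each bounded by $B$ and with total variance $v$, is $O(\sqrt{v\log N}+B\log N)$ with probability at least $1-N^{-10}$.
\item \emph{Anti-concentration} (Erd\H os \cite{erdos}). If $k$ of the real numbers $x_i$ have modulus at least $1$, then the random sum $\sum\pm x_i$ lies in a given interval of length $y$ with probability $O((y+1)/\sqrt k)$.
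\end{itemize}

\section{Structural results for polynomials with few sign changes}\label{sec:3}
In Sections \ref{sec:3}--\ref{sec:5} we take $g$ and $d$ as in Theorem \ref{thm:lower}, put $M=2M(S)$ and write
$$G(t)=2g(2\pi t)=\sum_{n\in\mathbf Z}b_ne(nt).$$
The $b_n$ are integers with $b_{-n}=b_n$ and $|b_n|\le M$. Let $\mathcal Z\subset\mathbf T$ be a set of $d$ points containing all sign changes of $G$, and let $\delta(t)=\dist(t,\mathcal Z)$. Our aim here is the following.
\begin{proposition}\label{prop:structure}
There are positive integers $h\le K$, with $K\ge Md$ and $\log K\ll Md\log(Md)$, such that $\Gamma=\{n: b_{n+h}\ne b_{n-h}\}$ has at most $K$ elements.
\end{proposition}
The hypothesis on sign changes is used through the next lemma.
\begin{lemma}\label{lem:weight}
If $v\ge0$ is Lipschitz on $\mathbf T$ and vanishes on $\mathcal Z$, then for every $D\ge1$,
\begin{equation}\label{eq:weight}
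\int|G|v\ll M\big(D^{1/2}\|v\|_2+D^{-1/2}\|v'\|_2\big).
\end{equation}
Moreover, $\int_{\delta(t)\ge\varepsilon}|G|\ll Md\log(2/\varepsilon)$ for $0<\varepsilon\le1$.
\end{lemma}
\begin{proof}
Multiply $v$, on each arc of $\mathbf T\setminus\mathcal Z$, by the sign of $G$ on that arc. The result $\tilde v$ is Lipschitz, and $\int|G|v=\int G\tilde v\le M\sum_n|\hat{\tilde v}(n)|$. Applying Cauchy--Schwarz separately to $|n|\le D$ and $|n|>D$ gives \eqref{eq:weight}.

For the second claim, restrict $\min(1,\delta(t)/\varepsilon)$ to one arc of length at least $2\varepsilon$. The Fourier coefficients of this trapezoid are $O(\min(1,|n|^{-1},\varepsilon^{-1}n^{-2}))$, so their moduli sum to $O(\log(2/\varepsilon))$. There are at most $d$ such arcs.
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop:structure}]
Let $\eta=c/(Md)$ and $D=\lceil Cd\log(Md)\rceil$, where $c$ is small and $C$ is large in terms of $c$. There are $2^D>(4D/\eta+1)^d$ subsums of $\sum_{n=1}^D2\cos2\pi nt$, so two of them differ by at most $\eta$ at every point of $\mathcal Z$. Their difference $P$ is a non-zero trigonometric polynomial of degree at most $D$ with coefficients in $\{0,\pm1\}$.

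Let $GP$ have $k$ non-zero coefficients, and put $\varepsilon=1/(dk)$. Then
$$\|GP\|_1\le\int|G|(|P|-\eta)_++\eta\int_{\delta(t)\ge\varepsilon}|G|+\int_{\delta(t)<\varepsilon}|GP|.$$
The first term is $O(MD)$ by \eqref{eq:weight}, since $\|P\|_2\ll D^{1/2}$ and $\|P'\|_2\ll D^{3/2}$. The second is $O(c\log(2dk))$ by Lemma \ref{lem:weight}. The third is $O(MD)$, since $|GP|\le2MDk$. Theorem \ref{thm:mps} gives $\log k\ll\|GP\|_1$, so for small $c$ we obtain $\log k\ll MD$.

On an interval where $\widehat{GP}$ vanishes, $(b_n)$ agrees with a two-sided solution of the linear recurrence given by the coefficients of $P$. This recurrence has order at most $2D$. If the interval contains more than $H=(2M+1)^{2D}+2D$ integers, then two blocks of $2D$ consecutive terms coincide, so the solution is periodic. It is therefore a combination of sequences $\zeta^n$, where $\zeta$ is a root of unity and a root of the characteristic polynomial.

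That polynomial has integer coefficients, so the distinct orders $q$ of its roots of unity satisfy $\sum\phi(q)\le2D$, where $\phi$ is Euler's function. Their product $h$ thus has $\log h\ll D$, and it is a period of every periodic solution. Hence each element of $\Gamma$ is within $h+H$ of one of the $k$ frequencies of $GP$, and the proposition follows.
\end{proof}

\section{$L^1$ bounds and the location of the breaks}\label{sec:4}
Put $\gamma_n=b_{n+h}-b_{n-h}$. This odd sequence has support $\Gamma$, and
\begin{equation}\label{eq:E}
E(t):=\sum_n\gamma_ne(nt)=-2i\sin(2\pi ht)G(t).
\end{equation}
Let $C_1$ be a large constant, and define
$$J=\lceil C_1M^2d\rceil,\qquad\Lambda=4J^3,\qquad\lambda=\Lambda^{30},\qquad X_j=K^5\lambda^j.$$
We call $j\in\{0,\dots,J-1\}$ \emph{occupied} if $\Gamma$ meets $[X_j,X_{j+1}]$. We call $j$ \emph{crowded} if there is a real interval of length $X_{j+1}/\Lambda^2$ all of whose points are within $X_{j+1}/\Lambda^3$ of $\Gamma$.
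\begin{proposition}\label{prop:scales}
The number of $j$ which are occupied or crowded is $O(M^2d)$, with a constant independent of $C_1$.
\end{proposition}
We first replace $E$ by a polynomial of small $L^1$ norm which still detects $\Gamma$. As in \cite{mps}, the tool is an outer function. Call $n\in\Gamma$ \emph{leading} if $\Gamma$ misses $(n-K^4,n)$.
\begin{lemma}\label{lem:outer}
There is a trigonometric polynomial $f$ with frequencies in $\Gamma+[0,K^4)$ such that $\|f\|_1\ll M\sqrt d$ and $|\hat f(n)|\ge e^{-2}$ for every leading $n$.
\end{lemma}
\begin{proof}
Let $w=\min(1,d\,\delta(t))$. By \eqref{eq:weight} with $D=d$ we have $\int|G|w\ll M\sqrt d$. The set where $w<y\le1$ has measure at most $2y$, so $\int\log w\ge-2$.

Let $W$ be the Fej\'er mean of $w^2$ of degree $K^4-1$. Then $W>0$, and $\int\log W\ge-4$ by concavity. Also $\|W-w^2\|_\infty\ll dK^{-4}\log K\ll K^{-2}$. By the Fej\'er--Riesz theorem, $W(t)=|Q(e(t))|^2$ for a polynomial $Q$ of degree less than $K^4$ with no zeros in the unit disc. Jensen's formula gives $|Q(0)|\ge e^{-2}$.

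Take $f(t)=Q(e(t))E(t)$. If $n$ is leading then $\hat f(n)=Q(0)\gamma_n$. Finally, $|Q(e(t))|\le w(t)+O(1/K)$ and $\|E\|_1\le2MK$, so $\|f\|_1\le2\int|G|w+O(M)$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop:scales}]
Let $\mathcal C=\{\lfloor n/K^5\rfloor:n\in\Gamma\}$. For $c\in\mathbf Z$ put
$$z_c(t)=\sum_n\hat f(n)\varphi(n/K^5-c)e(nt),\qquad\psi_t(\theta)=\sum_cz_c(t)e(c\theta).$$
Then $z_c=0$ unless $\dist(c,\mathcal C)\le4$. Since $|\Gamma|\le K$, each $n\in\Gamma$ has a leading point in $(n-K^5,n]$. Hence $\|z_c\|_1\ge e^{-2}$ for $c\in\mathcal C$. Poisson summation gives $\psi_t(\theta)=\sum_{k\in\mathbf Z}\hat\varphi(\theta+k)f(t+(\theta+k)/K^5)$, and so
\begin{equation}\label{eq:psi}
\int_0^1\|\psi_t\|_1\,dt\ll\|f\|_1\ll M\sqrt d.
\end{equation}
The $j$th element of $\mathcal C$ is among the first $9j$ integers of $\mathcal C+[-4,4]$. Applying Theorem \ref{thm:mps} to $\psi_t$ and integrating in $t$, we obtain
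\begin{equation}\label{eq:C}
\log|\mathcal C|\ll M\sqrt d.
\end{equation}

\emph{Crowded indices.} We use a Riesz product, as in the bound for dissociated sets in \cite{pichorides}. Let $j$ be crowded. In the corresponding interval take $J^3$ points with spacing $4X_{j+1}/\Lambda^3$, and move each to a nearest point of $\Gamma$. This yields a set $\mathcal C_j\subset\mathcal C$ of size $J^3$ whose mutual distances lie in $[\Lambda^{27}\lambda^j,\lambda^{j+1}]$.

Fix $t$. Put $q_j(\theta)=J^{-3}\sum_{c\in\mathcal C_j}\epsilon_ce(c\theta)$, where $|\epsilon_c|=1$ and $\bar\epsilon_cz_c(t)\ge0$. Let $\Xi=\sum_j|q_j|$, summed over crowded $j$. For $0\le x\le1$ we have $e^x\le e^{1/J}(1+2J^2x^2)$. Non-zero frequencies taken from distinct $|q_j|^2$ cannot sum to zero, so
$$\int e^\Xi\le e\int\prod_j(1+2J^2|q_j|^2)=e\prod_j(1+2/J)\le e^3.$$
We also have $|\psi_t|\le9|\mathcal C|\,\|\psi_t\|_1$. Jensen's inequality for the probability density $|\psi_t|/\|\psi_t\|_1$ therefore gives
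$$\sum_jJ^{-3}\sum_{c\in\mathcal C_j}|z_c(t)|\le\int|\psi_t|\,\Xi\le\|\psi_t\|_1\log(9e^3|\mathcal C|).$$
Integrating in $t$ and using \eqref{eq:psi} and \eqref{eq:C}, we find that there are $O(M^2d)$ crowded indices.

\emph{Occupied indices.} It remains to count the occupied $j\ge1$ for which $j-1$ is not crowded. For such $j$, some $x\in[X_j/2,X_j]$ is at distance more than $X_j/\Lambda^3$ from $\Gamma$. Let $n_j$ be the first element of $\Gamma$ after $x$. Then $X_j/2<n_j\le X_{j+1}$, the point $n_j$ is leading, and $\hat f$ vanishes on $[n_j-X_{j-1},n_j)$. Any $r$ such indices of the same parity thus satisfy the hypothesis of Lemma \ref{lem:paley}. It gives $r\ll\|f\|_1^2\ll M^2d$.
\end{proof}

\section{Proof of the lower bound}\label{sec:5}
We assume that
\begin{equation}\label{eq:contra}
|G(0)|>10MK\Lambda X_J
\end{equation}
and derive a contradiction. Put
$$p_X(x)=X^{-1}e^{-\pi x^2/X^2},\qquad u_X(x)=\sum_n\gamma_np_X(x-n),\qquad\sigma(X)=\sup_{x\in\mathbf R}|u_X(x)|.$$
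Since $p_Y=p_X*p_{\sqrt{Y^2-X^2}}$ for $Y>X$, the function $\sigma$ is non-increasing. Clearly $\sigma(X)\le2MK/X$. We will show that \eqref{eq:contra} prevents $\sigma(X)$ from decaying much faster than $1/X$, whereas at most scales it decays at least like $X^{-3/2}$. Note that $\log(MKX_J)\ll J\log\Lambda$, which is far smaller than $\Lambda^2$.

The integers $\sum_{k\le n}\gamma_k=\sum_{n-h<k\le n+h}b_k$ are at most $2hM$ in modulus, and their sum over $n$ is $2hG(0)$. So at least $|G(0)|/M$ of them are non-zero. By \eqref{eq:contra}, they are non-zero on some gap of $\Gamma$ of length at least $10\Lambda X_J$. At the midpoint $x$ of this gap, $|\int_{-\infty}^xu_{X_J}|\ge1/2$. The points at distance more than $\Lambda X_J$ from $\Gamma$ contribute at most $2MKe^{-\Lambda^2}<1/4$ to this integral. Hence
\begin{equation}\label{eq:sigmalow}
\sigma(X_J)\ge(8K\Lambda X_J)^{-1}.
\end{equation}
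It follows that for $1\le X\le X_J$,
\begin{equation}\label{eq:far}
|u_X(x)|\le2MKe^{-\Lambda^2}\le\Lambda^{-100}\sigma(X)\qquad\text{whenever }\dist(x,\Gamma)\ge\Lambda X.
\end{equation}

Call $j$ \emph{good} if it is neither occupied nor crowded, and $G$ has no sign change in $1/X_{j+1}\le|t|\le1/X_j$. By Proposition \ref{prop:scales}, at least $0.9J$ indices are good if $C_1$ is large.
\begin{lemma}\label{lem:decay}
If $j$ is good, then $\sigma(X_{j+1})\le\lambda^{-3/2}\sigma(X_j)$.
\end{lemma}
\begin{proof}
Write $X=X_j$, $Y=X_{j+1}$, $u=u_X$ and $\sigma=\sigma(X)$. Let $U=Y/\Lambda^4$ and $V=Y/\Lambda$. For $W\in\{U,V\}$ put $k_W(x)=W^{-1}\hat\varphi(x/W)$ and
$$v_W(x)=u*k_W(x)=\int_{\mathbf R}E(t)e^{-\pi X^2t^2}\varphi(Wt)e(-xt)\,dt.$$
The function $\varphi(Ut)-\varphi(Vt)$ is non-negative and supported on $1/V\le|t|\le2/U$. On this set $itE(t)=2t\sin(2\pi ht)G(t)$ has constant sign, because $G$ is even, $j$ is good and $U\ge4h$. Inserting the factor $V|t|\ge1$, we obtain
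$$\|v_U-v_V\|_\infty\le\frac V{2\pi}\,|v_U'(0)-v_V'(0)|.$$

We bound $v_W'(0)=\int u(x)k_W'(-x)\,dx$ by splitting the range of integration.
\begin{itemize}
\item Since $k_W$ is even, $|k_W'(x)|\ll|x|/W^3$. So $|x|\le2\Lambda X$ contributes $O(\sigma(\Lambda X)^2/U^3)=O(\sigma\Lambda^{-50}/U)$.
\item For $2\Lambda X\le|x|\le Y/2$ we may use \eqref{eq:far}, since $j$ is not occupied and $\Gamma=-\Gamma$. This range contributes $O(\sigma\Lambda^{-100}/U)$.
\item The range $|x|\ge Y/2$ contributes $O(\sigma\Lambda^{-100}/U)$ by the rapid decay of $\hat\varphi'$.
\end{itemize}
As $V/U=\Lambda^3$, we get $\|v_U-v_V\|_\infty\ll\sigma\Lambda^{-47}$.

Bernstein's inequality gives $\|v_V'\|_\infty\ll\|v_V\|_\infty/V$, so $|v_V|\ge\frac12\|v_V\|_\infty$ on some interval of length $V/\Lambda=Y/\Lambda^2$. Since $j$ is not crowded, this interval contains a point $x$ with $\dist(x,\Gamma)>\Lambda U$. By \eqref{eq:far} and the decay of $\hat\varphi$ we have $|v_U(x)|\ll\sigma\Lambda^{-100}$. Therefore $\|v_V\|_\infty\ll\sigma\Lambda^{-47}$.

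Finally, with $p=p_{\sqrt{Y^2-X^2}}$ we have $u_Y=v_V*p+u*(p-p*k_V)$. The kernel $k_V$ has integral $1$ and its higher moments vanish, so Taylor's theorem gives $\|p-p*k_V\|_{L^1(\mathbf R)}\ll(V/Y)^{100}$. Thus $\sigma(Y)\ll\sigma\Lambda^{-47}$, which suffices because $\lambda^{3/2}=\Lambda^{45}$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:lower}]
By \eqref{eq:sigmalow} and Lemma \ref{lem:decay},
$$(8K\Lambda X_0\lambda^J)^{-1}\le\sigma(X_J)\le\lambda^{-1.35J}\cdot2MK/X_0.$$
Hence $\lambda^{0.35J}\le16MK^2\Lambda$. This is false for large $C_1$, since $\log K\ll Md\log(Md)$. So \eqref{eq:contra} fails, and $\log|G(0)|\ll J\log\Lambda\ll M^2d\log(Md)$. This is \eqref{eq:main}. The bound for $Z(g)$ follows on considering separately whether or not $Md\le(\log|g(0)|)^2$.
\end{proof}

\section{A polynomial that is rarely small}\label{sec:6}
We now turn to Theorem \ref{thm:upper}, and the notation of Sections \ref{sec:3}--\ref{sec:5} is released. We may assume that $N$ is large.

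The construction in \cite{befl} dominates a Dirichlet kernel by a random polynomial. Its zeros come from the set where that polynomial is small, and from a neighbourhood of the origin. We deal with the origin by using a different random polynomial in each range of scales. We then add a step function supported where the sum is small, and round its coefficients. Such a correction, with signs chosen to keep the coefficients bounded, appears in the construction of flat Littlewood polynomials in \cite{bbmst}.

Our steps must have edges of width about $1/N$, and for a general set this would make the rounding error too large. We therefore take our polynomials to be long products. A product is small only when some shorter subproduct is small, so the set to be corrected has a much shorter description than the product itself.

\subsection*{Parameters}
Let $L=\log N$ and $s=692$. Let $\rho$ be the least power of $2$ exceeding $L^{C_2}$, where $C_2$ is a large constant. We write $X\lesssim Y$ for $X\le L^{O(1)}Y$, with an exponent independent of $C_2$. Put
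\begin{gather*}
\tau=\rho^{-s},\qquad R=\lceil\sqrt{L/\log L}\,\rceil,\qquad m=\tau^{-100R},\\
m_j=m\rho^{-2j},\qquad Q_j=2m^{2j},\qquad H_i=(m_im_{i+1}\cdots m_{i+s-1})^{1/2}.
\end{gather*}
All of these except $R$ are powers of $2$. We have $\log m\asymp\sqrt{L\log L}$ and $H_{i+1}=\tau H_i$. A factor $\tau$ absorbs every loss hidden in $\lesssim$, while every fixed power of $\tau$ is $m^{o(1)}$.

Let $n_*$ be the largest integer with $Q_{n_*}\le Nm^{-10^4}$. Then $n_*\le R$. All indices used below are at most $2R$, so
\begin{equation}\label{eq:sizes}
m^{0.99}\le m_j\le m,\qquad m^{s-0.04}\le H_i^2\le m^s.
\end{equation}
For signs $\epsilon_{j,k}$ to be chosen, define
$$P_j(x)=\frac2{\sqrt{m_j}}\sum_{k=1}^{m_j}\epsilon_{j,k}\cos(2\pi kQ_jx),\qquad F(x)=\sum_{i=0}^{n_*+60}H_i\sin(\pi Q_ix)\prod_{j=i}^{i+s-1}P_j(x).$$

The quotient $\sin(\pi Q_ix)/\sin\pi x$ is the sum of $e(\mu x)$ over $\mu\in\mathbf Z+\frac12$ with $|\mu|<Q_i/2$. So the $i$th term of $F(x)/\sin\pi x$ has coefficients $\pm1$ at the distinct frequencies $\mu+\sum_jk_jQ_j$ with $1\le|k_j|\le m_j$. These form $O(m^{s-1})$ runs of consecutive half-integers, and their moduli lie between $Q_{i+s-1}/2$ and $Q_{i+s}/2$. Hence
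\begin{equation}\label{eq:beta}
\frac{F(x)}{\sin\pi x}=2\sum_{0\le n<N/4}\beta_n\cos((2n+1)\pi x),\qquad\beta_n\in\{0,\pm1\},
\end{equation}
and the support of $\beta$ is a union of $\lesssim m^{s-1}$ intervals.

The intervals $I_\ell=[2^{-\ell-1},2^{-\ell})$ with $4\le2^{\ell+1}\le Q_{n_*}$ partition $[1/Q_{n_*},1/2)$. For each such $\ell$, define $i=i(\ell)$ by $Q_{i-1}<2^{\ell+1}\le Q_i$, and put $\mathcal N_\ell=\tau^{126}H_i^2$. Let $\mathcal B_\ell$ be the set of multiples of $2^{-\ell}m^{-2000}$ in the closure of $I_\ell$, and let $\mathcal B=\bigcup_\ell\mathcal B_\ell$.

A \emph{grid} on $I_\ell$ is a partition into $\mathcal N_\ell$ cells of equal measure whose indicators have the form
\begin{equation}\label{eq:cell}
1_C(x)=1_{J_0}(x)\prod_{a=1}^r1_{J_a}(2^{p_a}x),\qquad r\le s.
\end{equation}
Here $J_0\subset I_\ell$ is an interval of length at most $2^{-\ell}/m$, and the $J_a$ are arcs of $\mathbf T$. We require that $r$, the integers $p_a\ge0$ and all the lengths are the same for every cell, and that each factor jumps only at multiples of $2^{-\ell}m^{-2000}$.
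\begin{proposition}\label{prop:F}
The signs $\epsilon_{j,k}$ can be chosen so that the following holds for every $\ell$, with $i=i(\ell)$. There are ten grids on $I_\ell$, each with $\lesssim\tau^{26}\mathcal N_\ell$ cells designated as \emph{bad}, such that the union $E_\ell$ of all bad cells satisfies
$$|F|\le\tau^{51}H_i\ \text{ on }E_\ell,\qquad|F|\ge\tfrac12\tau^{60}H_i\ \text{ on }I_\ell\setminus E_\ell.$$
\end{proposition}
\begin{proof}
Choose the signs independently and uniformly. Concentration at $O(m)$ points of a period, together with Bernstein's inequality for the derivative, shows that with probability $1-o(1)$ we have $\|P_j\|_\infty\lesssim1$ for all $j$.

\emph{Factorisation.} Fix $\ell$, and let $H_i\Psi$ be the sum of the terms of $F$ with indices $i-1,\dots,i+60$. On $I_\ell$ each earlier term is $\lesssim m^{s/2}Q_{i-2}2^{-\ell}\lesssim m^{s/2-2}$, and each later term is $\lesssim\tau^{61}H_i$. Thus
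\begin{equation}\label{eq:FPsi}
|F-H_i\Psi|\lesssim\tau^{61}H_i\quad\text{on }I_\ell.
\end{equation}
All terms of $\Psi$ contain the $630$ factors $P_j$ with $i+61\le j\le i+690$. Divide these into ten groups of $63$, with products $Y_1,\dots,Y_{10}$. Then $\Psi=BY_1\cdots Y_{10}$ with $|B|\le\tau^{-2}$ and $|Y_\nu|\lesssim1$. Let $\Psi_\nu$ be this product with $Y_\nu$ omitted. We claim that
\begin{equation}\label{eq:omit}
|\Psi(x)|\le\tau^{60}\quad\Longrightarrow\quad|\Psi_\nu(x)|\le\tau^{52}\ \text{ for some }\nu.
\end{equation}
Indeed, if some $|Y_\nu(x)|\ge\tau^6$ then $|\Psi_\nu(x)|\le\tau^{54}$, and otherwise $|\Psi_1(x)|\le\tau^{54}|B(x)|$.

\emph{Small values are rare.} Fix $x$. Since $\max(|\cos\theta|,|\cos2\theta|)\ge1/2$, at least a quarter of the cosines in $P_j(x)$ have modulus at least $1/2$. Anti-concentration gives $\mathbf P(|P_j(x)-a|\le y)\ll y+m^{-1/3}$ for all real $a$.

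Let $\Pi$ be a homogeneous multilinear polynomial of degree at most $s$ in the independent variables $P_j(x)$, and let $c\neq0$ be one of its coefficients. Then
$$\mathbf P(|\Pi|\le y)\ll(y/|c|)^{1/2}+m^{-1/3}.$$
This follows by induction on the degree. Write $\Pi=P_j(x)\Pi_1+\Pi_0$, where $\Pi_1$ has the coefficient $c$, and condition on the other variables to get
$$\mathbf P(|\Pi|\le y)\ll\mathbf E\min(1,y/|\Pi_1|)+m^{-1/3}=\int_0^1\mathbf P(|\Pi_1|\le y/v)\,dv+m^{-1/3}.$$

We apply this to $\Psi_\nu(x)$ with $c=\sin\pi Q_ix$. The interval $I_\ell$ is a union of periods of $|\sin\pi Q_ix|$, so $\int_{I_\ell}|c|^{-1/2}\,dx\ll|I_\ell|$. There are $O(L)$ pairs $(\ell,\nu)$. By Markov's inequality we can fix the signs so that $\|P_j\|_\infty\lesssim1$ for all $j$ and
\begin{equation}\label{eq:rare}
|\{x\in I_\ell:|\Psi_\nu(x)|\le2\tau^{52}\}|\lesssim\tau^{26}|I_\ell|\qquad\text{for all }\ell,\nu.
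\end{equation}

\emph{The grids.} The function $\Psi_\nu$ depends only on the numbers $Q_jx\bmod2$, where $j$ runs over the $s-2$ indices in $[i-1,i+751]$ outside the $\nu$th group. Its derivative in each of them is $\lesssim m/\tau$. Put $2^p=m\tau^{-54}$. The binary digits of $x$ in positions $\log_2Q_j,\dots,\log_2Q_j+p$ determine $Q_jx\bmod2$ to within $2^{-p}$. So these $s-2$ blocks of digits determine $\Psi_\nu(x)$ to within $\tau^{52}$.

By \eqref{eq:sizes}, these digits take at most $m^{s-2+o(1)}\le\mathcal N_\ell/m$ values. The first $\ell+1$ digits are constant on $I_\ell$. Adjoin the positions $\ell+2,\dots,\ell+1+\kappa$, with $\kappa$ chosen so that exactly $\log_2\mathcal N_\ell$ selected positions exceed $\ell+1$. Then $m\le2^\kappa\le m^s$, and no selected position exceeds $\ell+2000\log_2m$. Prescribing the selected digits therefore defines a grid, with $|J_0|=2^{-\ell-1-\kappa}$.

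Call a cell of this grid bad if it contains a point where $|\Psi_\nu|\le\tau^{52}$. On a bad cell $|\Psi_\nu|\le2\tau^{52}$, and hence $|\Psi|\lesssim\tau^{52}$. The number of bad cells is bounded by \eqref{eq:rare}, and the bounds for $F$ follow from \eqref{eq:FPsi} and \eqref{eq:omit}.
\end{proof}

\section{Proof of the upper bound}\label{sec:7}
Let $N_1$ be the power of $2$ in $(N/4,N/2]$. For a sequence $(y_n)_{0\le n<N_1}$ and a power of two $T\le N_1$, let $\Omega_T(y)$ be the sum of $\osc_Jy=\max_Jy-\min_Jy$ over the dyadic blocks $J\subset[0,N_1)$ of length $T$. We begin with a rounding lemma.
\begin{lemma}\label{lem:round}
If $y_n\in[-1,1]$ for all $n$, then there are signs $\xi_n$ such that for all $0<x\le1/2$,
$$\sin(\pi x)\Big|\sum_{0\le n<N_1}(\xi_n-y_n)\cos2\pi nx\Big|\lesssim1+\max_T\ \min(1,Tx)\,\Omega_T(y)^{1/2}.$$
\end{lemma}
\begin{proof}
Working from long blocks to short ones, we give each dyadic block $J$ a random number
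$$c_J\in\{-1-\min_Jy,\ 1-\max_Jy\}.$$
We choose it to have conditional mean $c_{J^+}$, where $J^+$ is the parent of $J$, and we take $c_{J^+}=0$ for the top block. Blocks of the same length are treated independently, given the longer blocks.

Such a choice is possible because $c_{J^+}$ lies between the two permitted values. Below the top block, $c_{J^+}$ is within $\osc_{J^+}y$ of one of these values, so the conditional variance is at most $2\osc_{J^+}y$. Put $\xi_n=y_n+c_{\{n\}}\in\{\pm1\}$. Then $\xi-y=\sum_J(c_J-c_{J^+})1_J$.

For a block of length $T$ we have $\sin(\pi x)|\sum_{n\in J}\cos2\pi nx|\ll\min(1,Tx)$. The top block thus contributes $O(1)$. By concentration, the blocks of length $T<N_1$ contribute $\lesssim1+\min(1,Tx)\Omega_{2T}(y)^{1/2}$ with probability at least $1-N^{-10}$. We take a union bound over $T$ and over the multiples $x$ of $N^{-3}$. This suffices, since both sides of the claimed inequality have Lipschitz constant $O(N^2)$.
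\end{proof}
Next we construct the correction.
\begin{proposition}\label{prop:Phi}
There is a real even trigonometric polynomial $\Phi(x)=\sum_{|n|<N/4}y_ne(nx)$ with $|y_n|\le1$ and
\begin{equation}\label{eq:Omega}
\Omega_T(y)\lesssim\sum_\ell\mathcal N_\ell\min\Big(1,\frac{2^\ell}T+\frac1m\Big)\qquad\text{for all }T,
\end{equation}
which has the following property. If $x\in I_\ell$ and $\dist(x,\mathcal B)\ge m^{2s}/N$, then $|\sin(\pi x)\Phi(x)|$ is at least $2\tau^{51}H_{i(\ell)}$ when $x\in E_\ell$, and at most $1$ otherwise.
\end{proposition}
\begin{proof}
Let $C$ be a cell of a grid on $I_\ell$. Replace each factor in \eqref{eq:cell}, as a function of $x$, by its Fej\'er mean of degree $\lfloor N/4000\rfloor$, and call the product $\chi_C$. It has degree less than $N/4$ and values in $[0,1]$, and
\begin{equation}\label{eq:chi}
|\chi_C(x)-1_C(x)|\ll\frac1{N\dist(x,\mathcal B_\ell)}\qquad(x\in\mathbf T).
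\end{equation}
For $x\in I_\ell$ this holds because it holds for each factor, and for $x\notin I_\ell$ the first factor alone gives it. Consequently $\int\chi_C\le|C|+O(m^{2000}L/N)\le2^{-\ell}/\mathcal N_\ell$.

The Fourier coefficients of the smoothed first factor are bounded by $\omega_0(n)=\min(|J_0|,1/|n|)1_{|n|\le N}$. Their consecutive differences are $O(2^{-\ell}\omega_0(n))$, because $(e(-x)-1)1_{J_0}(x)$ has supremum and total variation $O(2^{-\ell})$, and $2^\ell\le N$. The coefficients of each other factor have a majorant of sum $O(L)$ which does not depend on the cell. Let $\omega$ be the convolution of all these majorants. Then for every cell of the grid,
$$|\hat\chi_C(n)|\le\min\big(\omega(n),2^{-\ell}/\mathcal N_\ell\big),\qquad|\hat\chi_C(n+1)-\hat\chi_C(n)|\ll2^{-\ell}\omega(n).$$
Moreover,
\begin{equation}\label{eq:omega}
\sum_n\omega(n)\lesssim1,\qquad\sum_{|J|=T}\max_J\omega\lesssim\frac1T+\frac{2^{-\ell}}m,
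\end{equation}
where $J$ runs over dyadic blocks. Indeed, both bounds hold for every translate of $\omega_0$.

For the $\nu$th grid on $I_\ell$, with $i=i(\ell)$, put
$$\Phi_{\ell,\nu}=3^\nu\tau^{51}H_i2^\ell\sum_{C\text{ bad}}\epsilon_C\chi_C.$$
Note that $\tau^{51}H_i(\tau^{26}\mathcal N_\ell)^{1/2}=\tau\mathcal N_\ell$. By concentration, we can choose the signs $\epsilon_C$ so that for all $n$,
\begin{align*}
|\hat\Phi_{\ell,\nu}(n)|&\lesssim\tau\min\big(1,\mathcal N_\ell2^\ell\omega(n)\big),\\
|\hat\Phi_{\ell,\nu}(n+1)-\hat\Phi_{\ell,\nu}(n)|&\lesssim\tau\mathcal N_\ell\,\omega(n).
\end{align*}
Define $\Phi(x)=\sum_{\ell,\nu}(\Phi_{\ell,\nu}(x)+\Phi_{\ell,\nu}(-x))$. Then $|y_n|\lesssim\tau$, so $|y_n|\le1$. The oscillation on a block is at most the total variation on it, and at most twice the maximum modulus on it. Together with \eqref{eq:omega}, this gives \eqref{eq:Omega}.

Now let $x\in I_\ell$ with $\dist(x,\mathcal B)\ge m^{2s}/N$. For each $\ell'$ we have $x\le\dist(x,\mathcal B_{\ell'})+2^{-\ell'}$. By \eqref{eq:chi}, replacing every $\chi_C$ by $1_C$ changes $\sin(\pi x)\Phi(x)$ by
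$$\lesssim m^{3s/2}\max_{\ell'}\Big(\frac{2^{\ell'}}N+\frac1{N\dist(x,\mathcal B_{\ell'})}\Big)\lesssim m^{-s/2}.$$
After this replacement $\Phi(x)$ vanishes if $x\notin E_\ell$. If $x\in E_\ell$, it equals $\tau^{51}H_i2^\ell$ times a non-empty signed sum of distinct numbers $3^\nu$, and such a sum has modulus at least $3$. Since $2^\ell\sin\pi x\ge1$, the result follows.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:upper}]
We place $\Phi$ on the even frequencies and $F$ on the odd ones. Apply Lemma \ref{lem:round} to the coefficients $y_n$ of $\Phi$, obtaining signs $\xi_n$. For $x\in I_\ell$ and $i=i(\ell)$, \eqref{eq:Omega} gives
$$\min(1,Tx)^2\,\Omega_T(y)\lesssim\sum_{\ell'}\mathcal N_{\ell'}\Big(\min(1,2^{\ell'-\ell})+\frac1m\Big)\lesssim\tau^{124}H_i^2.$$
For the last step, note that $\mathcal N_{\ell'}\le\tau^{124}H_i^2$ when $i(\ell')\ge i-1$. For the other $\ell'$ we have $2^{\ell'-\ell}\le m^{-2}$ and $\mathcal N_{\ell'}\le m^{0.04}H_i^2$. So the rounding error in Lemma \ref{lem:round} is $\lesssim\tau^{62}H_i$ on $I_\ell$.

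Next we turn $(\beta_n)_{0\le n<N_1}$ into a sequence of signs $\xi_n'$, by giving each maximal interval of zeros a single random sign. There are $\lesssim m^{s-1}$ such intervals, and each contributes $O(1)$ to $\sin(\pi x)\sum_n\xi_n'\cos((2n+1)\pi x)$. By concentration and a union bound as in Lemma \ref{lem:round}, the signs can be chosen so that the total contribution is $\lesssim m^{(s-1)/2}\le\tau^{62}H_i$ for all $x$.

Let
$$A_0=\{2n:\xi_n=1\}\cup\{2n+1:\xi_n'=1\}\subset[0,2N_1).$$
Form $A$ by adjoining to $A_0$ the $N-|A_0|$ consecutive integers starting at $2N_1$. Then $|A|=N$ and $A\subset[0,2N]$. For $0<t\le\pi$, a sum of $\cos nt$ over consecutive integers is $O(1/\sin(t/2))$, so
$$2f_A(t)=\sum_n\xi_n\cos2nt+\sum_n\xi_n'\cos(2n+1)t+O(1/\sin(t/2)).$$
Let $x\in I_\ell$, and let $t=\pi x$ or $t=\pi(1-x)$. Using \eqref{eq:beta} we obtain
$$\big|4\sin(\pi x)f_A(t)-\big(\sin(\pi x)\Phi(x)\pm F(x)\big)\big|\lesssim\tau^{62}H_i,$$
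with the plus sign in the first case and the minus sign in the second.

Suppose that $\dist(x,\mathcal B)\ge m^{2s}/N$. By Propositions \ref{prop:F} and \ref{prop:Phi}, we have $|\sin(\pi x)\Phi(x)\pm F(x)|\ge\frac13\tau^{60}H_i$, whether or not $x\in E_\ell$. Hence $|f_A(t)|\ge1$. Since $|\mathcal B|\le m^{O(1)}$ and $1/Q_{n_*}\le m^{O(1)}/N$, it follows that $|f_A|\ge1$ on $[0,\pi]$ outside $m^{O(1)}$ intervals of total length $m^{O(1)}/N$.

After merging intervals that meet, each of them has an endpoint $t_0$ with $|f_A(t_0)|\ge1$. Let such an interval have length $r$. We have $|f_A(z)|\le Ne^{2N|\operatorname{Im}z|}$ for complex $z$. Jensen's formula on the disc of radius $2r$ about $t_0$ therefore shows that the interval contains $O(\log N+Nr)$ zeros. Summing over the intervals and using that $f_A$ is even, we conclude that
$$Z(f_A)\le m^{O(1)}=\exp\big(O(\sqrt{\log N\log\log N})\big).\qedhere$$
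\end{proof}

\end{document}
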